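\documentclass[11pt]{article}
\usepackage{fullpage,times}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cF}{\mathcal{F}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newtheorem{question}{Question}
\newtheorem*{pcp}{Theorem (PCPs of proximity \cite{BGHSV06,DR06,Din07})}

\begin{document}

\title{On the Impossibility of Quasi-Polylogarithmic\\ Dimension Reduction in $\ell_p$, $p\neq 2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
How many coordinates does an $n$-point subset of $\ell_p$ need if its distances are to be kept up to a constant factor? For $p=2$ the answer is $\Theta(\log n)$. We show that for every other $1<p<\infty$, some sets need dimension $\exp(\exp(\Omega(\sqrt{\log\log n})))$, which exceeds every quasi-polynomial in $\log n$. More generally, distortion $D$ in $\ell_p^d$ requires $\log d\ge\log D\cdot\exp(\Omega(\sqrt{\log\log n/\log D}))$, so polylogarithmic dimension forces the distortion to be a power of $\log n$. The obstruction is that our sets need distortion $(\log n)^{\Omega(1/\log^2(1/\epsilon))}$ in $L_{p+\epsilon}$, where the linear theory suggests $(\log n)^{O(\epsilon)}$.
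\end{abstract}

\section{Introduction}

The Johnson--Lindenstrauss Lemma \cite{JL84} places any $n$ points of $\ell_2$ in $O(\log n)$ dimensions with constant distortion. In the same paper, Johnson and Lindenstrauss asked what survives in other spaces. At the two ends of the $\ell_p$ scale almost nothing does: constant distortion may require $n^{\Omega(1)}$ coordinates in $\ell_1$ \cite{BC05} and in $\ell_\infty$ \cite{Mat96}.

The range $1<p<\infty$ has been much harder; see the survey \cite{Nao18}. Bartal, Gottlieb and Neiman \cite{BGN13}, and independently Lafforgue and Naor \cite{LN14}, showed that for $p>2$ the dimension must grow with $n$ even when the doubling constant is bounded. The bound in \cite{BGN13} is $\Omega(\log n)$, which leaves room for a full analogue of the JL Lemma. Naor and Ren \cite{NR26a} recently raised the bound for general sets to $(\log n)^{p/2-o(1)}$ when $p>2$, and conjectured that $O(\log n)$ dimensions are also insufficient when $1<p<2$. In the other direction, it is proved in \cite{OAI26a} that $n^{o(1)}$ dimensions always suffice. These results leave open whether a weaker form of the lemma holds.

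\begin{question}\label{q:main}
Let $1<p<\infty$ and $p\ne2$. Does every $n$-point subset of $\ell_p$ embed with constant distortion into $\ell_p^d$, for some $d$ that is polynomial, or at least quasi-polynomial, in $\log n$?
\end{question}

We give a negative answer for every such $p$, in the form of a tradeoff.

\begin{theorem}\label{thm:main}
For every $p\in(1,\infty)\setminus\{2\}$ there is $c=c(p)>0$ with the following property. Whenever $2\le D\le(\log n)^c$, there is an $n$-point set $A\subseteq\ell_p$ all of whose embeddings into $\ell_p^d$ with distortion at most $D$ satisfy
\[
\log d\ \ge\ \log D\cdot\exp\left(c\sqrt{\frac{\log\log n}{\log D}}\right)~.
\]
\end{theorem}

For constant $D$ this gives
\[
d\ge\exp\left(\exp\left(\Omega\left(\sqrt{\log\log n}\right)\right)\right)~,
\]
which eventually exceeds $\exp((\log\log n)^B)$ for every $B$. At the other end of the tradeoff, take $\log D=\log\log n/(C\log^2B)$ with $B\ge3$ fixed and $C=C(p)$ large. We find that dimension $(\log n)^B$ forces distortion $(\log n)^{\Omega(1/\log^2B)}$. Distortion $O(\log n)$ is attainable in this dimension for every metric \cite{Bou85,LLR95}, so the optimal distortion is $(\log n)^{\Theta(1)}$.

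Theorem~\ref{thm:main} follows from a statement that does not mention dimension.

\begin{theorem}\label{thm:shift}
For every $p\in(1,\infty)\setminus\{2\}$ there is $c=c(p)>0$ with the following property. For all $0<\epsilon\le c$ and $n\ge3$, there is an $n$-point subset of $\ell_p$ whose every embedding into $L_{p+\epsilon}$ has distortion at least
\[
c\,(\log n)^{c/\log^2(1/\epsilon)}~.
\]
\end{theorem}

An $m$-dimensional subspace of $L_p$ embeds into $L_{p+\epsilon}$ with distortion $m^{\epsilon}$ (Remark~\ref{rem:sub}). The usual dictionary of the Ribe program replaces $m$ by $\log n$, and so predicts distortion $(\log n)^{O(\epsilon)}$ for $n$-point sets. Theorem~\ref{thm:shift} refutes this prediction.

We do not determine the optimal dimension. The upper bound of \cite{OAI26a} is $\exp((\log n)^{\gamma})$ with $\gamma<1$, so for constant distortion $\log\log d$ lies between $\Omega(\sqrt{\log\log n})$ and $O(\log\log n)$. Also, unlike the sets in \cite{BGN13,LN14}, ours do not have a bounded doubling constant.

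\paragraph{Techniques.}
Our set is a union of nets in subspaces of $L_p(\Omega)$, and these subspaces are arranged in a tree. An embedding of the set yields linear maps on the subspaces that agree along the edges of the tree. The quantity $\log n$ is polynomial in the dimension of the subspaces and in the logarithm of their number. This allows $\Omega$ to be far larger than the dimension of any one subspace.

We take $\Omega$ to be a set of long messages, and put the functions of a short random hash of the message in the root subspace. We also put there the bits of a locally checkable proof that these hashes come from one message. A coordinate of the embedding that loses almost nothing must then resemble evaluation at a single message. Going down the tree, the message is revealed one symbol at a time, and such a coordinate is forced to follow its message all the way to one leaf. Concentration of this kind is expensive in $L_{p+\epsilon}$, so a constant fraction is lost in any case. Tensor powers amplify the loss. The key estimate is Lemma~\ref{lem:collision}, which says that for $p\ne2$ the collisions of a hash function are nearly invisible to bounded operators on $L_p$.

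Several ingredients are borrowed. The hash is a tree hash in the style of Wegman and Carter \cite{WC81}, and we follow it along one path as in the sum-check protocol \cite{LFKN92}. PCPs and tensor powers were combined to study matrix $p$-norms in \cite{BV11}. Passing from $\ell_p^d$ to a nearby exponent is the idea of Lee and Naor \cite{LN04}. The averaging of derivatives in Section~\ref{sec:linear} adapts Bourgain's discretization argument \cite{Bou87}, in the form given in \cite{GNS12}.

\subsection{Related Work}

The upper bound of \cite{OAI26a} is $d\le\exp(C(\log n)^{\gamma})$ for any fixed distortion larger than $1$, with $\gamma=2-p$ for $p<2$ and $\gamma=1-2/p$ for $p>2$. The question that motivated \cite{BGN13,LN14} was whether doubling subsets of $\ell_2$ embed in bounded dimension. It was answered negatively in \cite{OAI26b}.

The standard examples for embedding $\ell_p$ into $L_{p+\epsilon}$ are the cube when $p<2$ \cite{Enf69} and grids when $p>2$ \cite{NS16}. Both have distortion $(\log n)^{O(\epsilon)}$. For embeddings into Hilbert space, the prediction of the linear theory is posed in \cite{NR26b} as the nonlinear Lewis problem. Theorem~\ref{thm:shift} does not address that problem, since it concerns only exponents close to $p$.

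\paragraph{Lower bounds on dimension reduction.}
The closest earlier bound is that of Naor and Ren \cite{NR26a}: for $p>2$, a net of the Euclidean sphere needs $\Omega((\log n/(\log\log n)^2)^{p/2})$ coordinates. For \emph{linear} embeddings, dimension $\Omega(n)$ may be needed whenever $p\neq2$ \cite{LMN05}.

Our argument is close in spirit to two results on approximation properties. Davie \cite{Dav73} disproved the approximation property for subspaces of $\ell_p$, $p>2$, by telescoping many terms that are small for every bounded operator. Bourgain \cite{Bou92} showed that a bounded operator on $L_p$, $p\ne2$, which fixes an $m$-dimensional subspace may need rank superpolynomial in $m$. We do not use either result.

\section{Construction}\label{sec:construction}

Fix $p\in(1,\infty)\setminus\{2\}$. All normed spaces are real, and the constants $c,C$ and those in $O(\cdot)$ depend only on $p$. Let $p^*=\max\{p,p/(p-1)\}$. Since $p^*>2$, we may fix a positive integer $r$ with
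\begin{equation}\label{eq:r}
\frac r2-\frac{r+1}{p^*}\ge1~.
\end{equation}
The construction depends on a small $\epsilon>0$ and an integer $s\ge1$. Put
\[
t=p+\epsilon~,\qquad k=\lceil\log_2(1/\epsilon)\rceil~,\qquad W=2^k~,\qquad q=W^2~,
\]
and let $\F$ be the field with $q$ elements. It has characteristic $2$.

\paragraph{Messages and hashes.}
Let $\Omega=(\F^r)^W$, with the uniform probability measure. Write the symbols $\omega_1,\dots,\omega_W$ of a message $\omega\in\Omega$ on the leaves of a complete binary tree of height $k$. A \emph{seed} is a tuple $\Theta=(\Theta_1,\dots,\Theta_k)$ of $r\times r$ matrices over $\F$. Given a seed, every vertex $y$ receives a value $H_y(\omega)\in\F^r$. The value of a leaf is its symbol. If $y$ has height $i$ and children $y0,y1$, then
\[
H_y=H_{y0}+\Theta_iH_{y1}~.
\]
Let $H$ be the value at the root. For $\omega\in\Omega$ define a function on $\Omega$ by
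\[
\phi_\omega(\omega')=\Pr_\Theta\left[H(\omega')=H(\omega)\right]~,
\]
where the seed is uniformly random.

Fix a seed and a leaf $j$. As $y$ runs down the path from the root to the parent of $j$, list the $r$ coordinates of $H_{y1}$. This gives functions $\beta_1,\dots,\beta_{rk}:\Omega\to\F$. Put $R_l=(H,\beta_1,\dots,\beta_l)$ for $0\le l\le rk$. Since $H_y$ and $H_{y1}$ determine $H_{y0}$, we have the following two facts.
\begin{itemize}
\item If $\beta_l$ was listed as a coordinate of $H_{y1}$, then $R_{l-1}$ determines $H_y$.
\item $R_{rk}$ determines $\omega_j$.
\end{itemize}
Let $\cF\subseteq L_p(\Omega)$ be the span of all real functions of $R_{rk}$, over all seeds and leaves. Then $\dim\cF\le Wq^{r^2k}q^{r(k+1)}=2^{O(k^2)}$.

\paragraph{Tests.}
For each seed and each additive character $\chi$ of $\F^r$, the function $\chi\circ H$ takes values $\pm1$. List these functions as $x_1,\dots,x_N$, where $N=q^{r^2k+r}$. By orthogonality of characters,
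\begin{equation}\label{eq:phi}
\phi_\omega=\frac1N\sum_{i=1}^Nx_i(\omega)\,x_i~.
\end{equation}
The strings $x(\omega)=(x_1(\omega),\dots,x_N(\omega))$ form a binary linear code, written multiplicatively. Hence a Boolean circuit of size $O(N^2)$ accepts exactly these strings. We apply to this circuit the following form of the PCP theorem, with Boolean values written as $\pm1$.

\begin{pcp}
There are absolute constants $b\in\mathbb N$ and $\gamma_0>0$ such that the following holds. For every Boolean circuit of size $S\ge2$ with $N\le S$ input variables, there are auxiliary Boolean variables and a list of at most $S^b$ constraints, each on at most $b$ variables, with two properties.
\begin{enumerate}
\item Every accepted input extends to an assignment that satisfies all the constraints.
\item If an assignment violates less than a $\gamma_0$ fraction of the constraints, then its input part differs from some accepted input in at most $N/8$ places.
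\end{enumerate}
\end{pcp}

For each $\omega$ fix a satisfying extension of $x(\omega)$. Every variable is now a $\pm1$-valued function on $\Omega$. A \emph{test} $I$ is a pair consisting of a constraint and an index $i\le N$. It reads the variables of the constraint together with $x_i$. Repeating variables if necessary, we let every test read a list of exactly $b+1$ variables. For each of the $J=2^{b+1}$ sign patterns $a$, let $\one_{I,a}$ be the indicator of the set of messages on which this list takes the value $a$. Let $E$ be the span of all the functions $\one_{I,a}$. It has dimension $2^{O(k^2)}$, and it contains the constants, the variables read by the tests, and every $\phi_\omega$.

\paragraph{Trees of subspaces.}
A \emph{tree of subspaces} is a finite rooted tree whose nodes $\alpha$ carry subspaces $V_\alpha$ of one $L_p$ space, each containing the subspace of the parent. A \emph{coherent map} $T$ from such a tree to a normed space $Z$ is a family of linear maps $T_\alpha:V_\alpha\to Z$, each extending the map of the parent. Maps on different branches need not agree where their domains meet. We put $\|T\|=\max_\alpha\|T_\alpha\|$. If $u$ lies in the root subspace, we write $Tu$ for its image.

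The nodes of our basic tree $\cU$ are the words $\alpha$ over $\F^r$ of length at most $W$. The parent of a word is obtained by deleting its last symbol. Let $\Omega_\alpha$ be the set of messages that begin with $\alpha$. The subspace at $\alpha$ is
\[
U_\alpha=E+\sum_{\alpha'\text{ a prefix of }\alpha}\one_{\Omega_{\alpha'}}\cdot\cF~,
\]
where $\alpha$ and the empty word both count as prefixes.

The nodes of the power $\cU^s$ are the tuples $(\alpha_1,\dots,\alpha_s)$ of nodes of $\cU$. The parent of a tuple is obtained by deleting the last symbol of its last nonempty word. The subspace at this tuple is $U_{\alpha_1}\otimes\dots\otimes U_{\alpha_s}\subseteq L_p(\Omega^s)$.

\paragraph{The point set.}
Take $M=2^{Csk^2}$, with $C$ a large enough integer. Then $\cU^s$ has height at most $M$, has at most $2^M$ nodes, and all its subspaces have dimension at most $M$. Put
\[
\kappa=M^{-4M}~,\qquad\delta=\kappa^{M+3}~.
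\]
In each subspace of $\cU^s$ choose a $\delta$-net, of size at most $(9/\delta)^M$, of the ball of radius $3$. Let $A_s$ be the union of these nets. It lies in $L_p(\Omega^s)$, which is isometric to a subspace of $\ell_p$, and
\begin{equation}\label{eq:size}
\log|A_s|\le M+M\log(9/\delta)\le M^4~,\qquad\text{so that}\qquad\log\log|A_s|\le O(sk^2)~.
\end{equation}

\section{Distortion-Dimension Tradeoff}

From now on $\ell_t$ stands for $\ell_t^m$ with an arbitrary finite $m$. Absolute values, maxima and square roots of vectors are taken coordinatewise. We play two lemmas against each other. The first replaces an embedding of $A_s$ by coherent maps, and is proved in Section~\ref{sec:linear}.

\begin{lemma}\label{lem:linear}
Suppose that $A_s$ embeds into $\ell_t$ with distortion $D\le M$. Then there is a random coherent map $T$ from $\cU^s$ to $\ell_t$ such that always $\|T\|\le2D$, and $\E\|Tu\|_t\ge\|u\|_p/2$ for every $u$ in the root subspace.
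\end{lemma}

The second says that every coherent map on $\cU$ loses a constant factor at the root. The point is that this factor does not tend to $1$ as $t$ tends to $p$.

\begin{lemma}\label{lem:main}
There is $\eta=\eta(p)\in(0,1/2)$ such that the following holds whenever $\epsilon\le c$. There are finitely many vectors $u_i$ in the root subspace of $\cU$, with $\sum_i\|u_i\|_p^t=1$, such that every coherent map $T$ from $\cU$ to $\ell_t$ satisfies
\[
\sum_i\|Tu_i\|_t^t\le(1-\eta)\|T\|^t~.
\]
\end{lemma}

To prove Lemma~\ref{lem:main} we estimate $\max_\omega|T\phi_\omega|$ from both sides. Lemmas~\ref{lem:collision} and~\ref{lem:descent} show that it is always small. Lemma~\ref{lem:rigid} shows that it is large unless $T$ loses a constant factor.

We use the square function inequality. If $T$ maps a subspace of $L_p$ linearly into $\ell_t$, then
\begin{equation}\label{eq:sq}
\Big\|\Big(\sum_i|Tg_i|^2\Big)^{1/2}\Big\|_t\le\|T\|\cdot\Big\|\Big(\sum_ig_i^2\Big)^{1/2}\Big\|_p~.
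\end{equation}
To see this, let $\xi_i$ be independent standard Gaussians. The left side, multiplied by $(\E|\xi_1|^t)^{1/t}$, equals $(\E\|T\sum\xi_ig_i\|_t^t)^{1/t}$. Since $t\ge p$, Minkowski's inequality gives
\[
\Big(\E\Big\|\sum\xi_ig_i\Big\|_p^t\Big)^{1/t}\le\Big\|\Big(\E\Big|\sum\xi_ig_i\Big|^t\Big)^{1/t}\Big\|_p=(\E|\xi_1|^t)^{1/t}\,\Big\|\Big(\sum g_i^2\Big)^{1/2}\Big\|_p~.
\]

The next lemma treats a single hashing step, in which a pair $(G,\beta)$ is compressed to $G+\beta\tau$. The maps $R_\tau$ may carry arbitrary further information.

\begin{lemma}\label{lem:collision}
Let $\Omega'\subseteq\Omega$, $G:\Omega\to\F^r$ and $\beta:\Omega\to\F$. For each $\tau\in\F^r$, let $R_\tau$ be a map on $\Omega$ that determines $G+\beta\tau$. Let $U\subseteq L_p(\Omega)$ be a subspace that contains $\one_{\Omega'}\,g$ for every $\tau$ and every real function $g$ of $(R_\tau,\beta)$. Put
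\[
\psi_\omega(\omega')=\one_{\Omega'}(\omega')\cdot\Pr_\tau\left[R_\tau(\omega')=R_\tau(\omega)\text{ and }\beta(\omega')\ne\beta(\omega)\right]~.
\]
Then every linear map $T:U\to\ell_t$ satisfies
\[
\Big\|\max_{\omega\in\Omega}|T\psi_\omega|\Big\|_t\le\frac1q\,\|T\|\,\|\one_{\Omega'}\|_p~.
\]
\end{lemma}

\begin{proof}
Call $L=(G,\beta)$ the \emph{label}. It takes at most $Q=q^{r+1}$ values, and it is a function of $(R_\tau,\beta)$ for every $\tau$. For labels $\lambda=(G_0,\beta_0)$ and $\lambda'=(G_0',\beta_0')$, write $\lambda\sim_\tau\lambda'$ if $\beta_0\ne\beta_0'$ and $G_0+\beta_0\tau=G_0'+\beta_0'\tau$. A given pair of labels is related in this way for at most one $\tau$. The event in the definition of $\psi_\omega$ holds exactly when $R_\tau(\omega')=R_\tau(\omega)$ and $L(\omega')\sim_\tau L(\omega)$.

For each label $\lambda$, each $\tau$ and each value $z$ of $R_\tau$, define an element of $U$ by
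\[
g_{\lambda,\tau,z}=\begin{cases}\one_{\Omega'}\,\one[R_\tau=z]\,\one[L\sim_\tau\lambda]&\text{if }p>2~,\\ \one_{\Omega'}\,\one[R_\tau=z]\,\one[L=\lambda]&\text{if }p<2~.\end{cases}
\]
Let $S_\lambda=(\sum_{\tau,z}|Tg_{\lambda,\tau,z}|^2)^{1/2}$.

Suppose first that $p>2$. Then $\psi_\omega=q^{-r}\sum_\tau g_{L(\omega),\tau,R_\tau(\omega)}$, so the Cauchy--Schwarz inequality gives $|T\psi_\omega|\le q^{-r/2}S_{L(\omega)}$. For fixed $\lambda$, the functions $g_{\lambda,\tau,z}$ are indicators of disjoint subsets of $\Omega'$. Hence $\|S_\lambda\|_t\le\|T\|\|\one_{\Omega'}\|_p$ by \eqref{eq:sq}, and
\[
\Big\|\max_\omega|T\psi_\omega|\Big\|_t\le q^{-r/2}\Big(\sum_\lambda\|S_\lambda\|_t^t\Big)^{1/t}\le q^{-r/2}Q^{1/p}\,\|T\|\,\|\one_{\Omega'}\|_p~.
\]

Suppose now that $p<2$. Then $\psi_\omega=q^{-r}\sum g_{\lambda,\tau,R_\tau(\omega)}$, where the sum is over the pairs $(\lambda,\tau)$ with $\lambda\sim_\tau L(\omega)$. Each $\lambda$ occurs at most once, so $|T\psi_\omega|\le q^{-r}\sum_\lambda S_\lambda$. Here $\sum_{\tau,z}g_{\lambda,\tau,z}^2=q^r\one_{\Omega'\cap\{L=\lambda\}}$. By \eqref{eq:sq} and H\"older's inequality,
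\[
\Big\|\max_\omega|T\psi_\omega|\Big\|_t\le q^{-r/2}\,\|T\|\sum_\lambda\|\one_{\Omega'\cap\{L=\lambda\}}\|_p\le q^{-r/2}Q^{1-1/p}\,\|T\|\,\|\one_{\Omega'}\|_p~.
\]
In both cases the coefficient is $q^{-r/2}Q^{1/p^*}$, which is at most $1/q$ by \eqref{eq:r}.
\end{proof}

Up to collisions, $\phi_\omega$ is the indicator of the single point $\omega$. We now remove the collisions by descending to the leaf $\omega$ of $\cU$.

\begin{lemma}\label{lem:descent}
Every coherent map $T$ from $\cU$ to $\ell_t$ satisfies
\[
\Big\|\max_{\omega\in\Omega}|T\phi_\omega|\Big\|_t\le\Delta\|T\|~,\qquad\text{where }\ \Delta=\frac{2rk}{W}+q^{-1/(pt)}~.
\]
\end{lemma}

\begin{proof}
Fix $j\le W$, and let $\beta_l$ and $R_l$ be the functions attached to the $j$-th leaf of the hash. Define
\[
\Psi^j_\omega(\omega')=\sum_{l=1}^{rk}\Pr_\Theta\left[R_{l-1}(\omega')=R_{l-1}(\omega)\text{ and }\beta_l(\omega')\ne\beta_l(\omega)\right]~.
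\]
This is the probability that $H$ agrees on $\omega$ and $\omega'$ while $R_{rk}$ does not. Since $R_{rk}$ determines the $j$-th symbol,
\begin{equation}\label{eq:agree}
\Psi^j_\omega(\omega')=\phi_\omega(\omega')\qquad\text{whenever }\omega'_j\ne\omega_j~.
\end{equation}

Consider the $l$-th summand. Say that $\beta_l$ is the $a$-th coordinate of $H_{y1}$, where $y$ has height $i$. Let $\tau$ be the $a$-th column of $\Theta_i$, and condition on the rest of the seed. The values $H_{y0}$ and $H_{y1}$ depend only on $\Theta_1,\dots,\Theta_{i-1}$. Therefore $H_y=G+\beta_l\tau$, where neither $G$ nor $\beta_l$ depends on $\tau$. Moreover, $R_{l-1}$ determines $H_y$. So Lemma~\ref{lem:collision} applies with $R_\tau=R_{l-1}$, $\Omega'=\Omega_\alpha$ and $U=U_\alpha$, for any node $\alpha$. Averaging over the rest of the seed and summing over $l$, we get
\begin{equation}\label{eq:node}
\Big\|\max_\omega\big|T_\alpha(\one_{\Omega_\alpha}\Psi^j_\omega)\big|\Big\|_t\le\frac{rk}q\,\|T\|\,\|\one_{\Omega_\alpha}\|_p~.
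\end{equation}

Let $\omega|h$ be the prefix of $\omega$ of length $h$. The sets $\Omega_\alpha$ with $\alpha$ of length $h$ partition $\Omega$, and $t\ge p$, so $\sum_\alpha\|\one_{\Omega_\alpha}\|_p^t\le1$. Summing the $t$-th power of \eqref{eq:node} over these $\alpha$ gives
\begin{equation}\label{eq:level}
\Big\|\max_\omega\big|T_{\omega|h}(\one_{\Omega_{\omega|h}}\Psi^j_\omega)\big|\Big\|_t\le\frac{rk}q\,\|T\|\qquad\text{for all }h\text{ and }j~.
\end{equation}

Now split $\Omega\setminus\{\omega\}$ according to the first symbol that differs from $\omega$. By \eqref{eq:agree} and $\phi_\omega(\omega)=1$,
\[
\phi_\omega=\one_{\{\omega\}}+\sum_{j=1}^W\left(\one_{\Omega_{\omega|(j-1)}}\Psi^j_\omega-\one_{\Omega_{\omega|j}}\Psi^j_\omega\right)~.
\]
All the terms lie in $U_\omega$, so we may apply $T_\omega$. By coherence, the left side becomes $T\phi_\omega$, and each of the $2W$ terms in the sum becomes a term of the kind bounded in \eqref{eq:level}. Together these contribute at most $(2Wrk/q)\|T\|=(2rk/W)\|T\|$. For the remaining term,
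\[
\Big\|\max_\omega|T_\omega\one_{\{\omega\}}|\Big\|_t\le\Big(\sum_\omega\|T_\omega\one_{\{\omega\}}\|_t^t\Big)^{1/t}\le|\Omega|^{1/t-1/p}\,\|T\|~.
\]
Finally, $|\Omega|^{1/t-1/p}=q^{-rW\epsilon/(pt)}\le q^{-1/(pt)}$, because $W\epsilon\ge1$.
\end{proof}

For the opposite estimate, fix $p_1>p$ on the same side of $2$ as $p$, and assume that $t\le p_1$. For $y\in\R^J$ and independent random signs $\xi_a$, consider the two quantities
\[
\sum_a|y_a|^t\qquad\text{and}\qquad\E\Big|\sum_a\xi_ay_a\Big|^t~.
\]
The number $\|y\|_2^t$ lies between them. If $p>2$ the first is always the smaller, and if $p<2$ the second is. Denote the smaller by $\mathsf s(y)$ and the larger by $\mathsf l(y)$. Since $t\ne2$, we have $\mathsf s(y)<\mathsf l(y)$ unless $y$ has at most one nonzero entry.

For a linear functional $v$ on $E$ and a test $I$, let $y_I=(v(\one_{I,a}))_a\in\R^J$. Averaging over a uniformly random test, put
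\[
\mathsf S(v)=\E_I\,\mathsf s(y_I)~,\qquad\mathsf L(v)=\E_I\,\mathsf l(y_I)~.
\]
These two numbers coincide when $v$ is evaluation at a message. The next lemma is an approximate converse.

\begin{lemma}\label{lem:rigid}
There is $\eta_0=\eta_0(p)\in(0,1)$ such that every linear functional $v$ on $E$ satisfies
\[
\mathsf S(v)\le(1-\eta_0)\,\mathsf L(v)+4^t\max_\omega|v(\phi_\omega)|^t~.
\]
\end{lemma}

\begin{proof}
Let $\zeta=\min\{1/32,\gamma_0/16\}$ and $e(y)=\|y\|_1-\|y\|_\infty$. The set of pairs $(y,t)\in\R^J\times[p,p_1]$ with $\mathsf l(y)=1$ and $e(y)\ge\zeta$ is compact, and $\mathsf l-\mathsf s$ is positive on it. By homogeneity, there is $K=K(p)\ge1$ such that
\[
e(y)^t\le\zeta^t\,\mathsf l(y)+K\,(\mathsf l(y)-\mathsf s(y))\qquad\text{for all }y~.
\]
Set $\eta_0=\zeta^{p_1}/K$. We may assume that $\mathsf L(v)=1$ and $\mathsf S(v)>1-\eta_0$. Since $\mathsf S(v)\le1$, it is enough to find $\omega$ with $|v(\phi_\omega)|\ge1/4$.

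Write $e_I=e(y_I)$. The last display gives $(\E e_I^t)^{1/t}\le2\zeta$. For every test, the entries of $y_I$ add up to $v(1)$. Hence
\[
\mathsf l(y_I)^{1/t}\le\|y_I\|_1\le|v(1)|+2e_I~.
\]
It follows that $1\le|v(1)|+4\zeta$, and so $|v(1)|\ge1/2$. Divide $v$ by $v(1)$. Now $v(1)=1$ and $\E e_I\le4\zeta$, and it is enough to find $\omega$ with $v(\phi_\omega)\ge1/2$.

Let $a^I$ be a pattern at which $|y_{I,a}|$ is largest. If $w$ is the $h$-th variable read by $I$, then $w=\sum_aa_h\one_{I,a}$. Therefore
\begin{equation}\label{eq:round}
|v(w)-a^I_h|=\Big|\sum_a(a_h-a^I_h)\,y_{I,a}\Big|\le2e_I~.
\end{equation}
Assign to each variable $w$ a value $\sigma(w)\in\{\pm1\}$ nearest to $v(w)$. If $e_I<1/2$, then by \eqref{eq:round} the list read by $I$ receives the pattern $a^I$. This pattern occurs for some message, because $y_{I,a^I}\ne0$. It therefore satisfies the constraint of $I$. Consequently, the fraction of constraints that $\sigma$ violates is at most $\Pr[e_I\ge1/2]\le8\zeta<\gamma_0$.

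By the second property of the PCP, there is a message $\omega$ with $\sigma(x_i)=x_i(\omega)$ for all but $N/8$ indices $i$. By \eqref{eq:round}, the average of $|v(x_i)-\sigma(x_i)|$ over $i$ is at most $2\E e_I\le8\zeta$. Using \eqref{eq:phi},
\[
v(\phi_\omega)=\frac1N\sum_ix_i(\omega)\,v(x_i)\ge\frac34-8\zeta\ge\frac12~.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:main}]
Each of $\mathsf S$ and $\mathsf L$ has the form $v\mapsto\sum_i|v(u_i)|^t$ for a finite list of vectors $u_i\in E$. Call $\sum_i\|u_i\|_p^t$ the mass of the list. One list consists of multiples of the functions $\sum_a\xi_a\one_{I,a}$, and has mass $1$. The other consists of multiples of the functions $\one_{I,a}$. Its mass is $\E_I\sum_a\|\one_{I,a}\|_p^t$, which lies between $J^{1-t/p}\ge J^{-\epsilon}$ and $1$.

Let $(u_i)$ be the list for $\mathsf S$. Apply Lemma~\ref{lem:rigid} to each coordinate of $T$ and add the results. The terms $\mathsf L(v)$ add up to at most $\|T\|^t$, so Lemma~\ref{lem:descent} gives
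\[
\sum_i\|Tu_i\|_t^t\le\left(1-\eta_0+(4\Delta)^t\right)\|T\|^t~.
\]
Rescaling the list to have mass $1$ multiplies this bound by at most $J^\epsilon$. As $\epsilon\to0$ we have $\Delta\to0$ and $J^\epsilon\to1$. So the lemma holds with $\eta=\eta_0/2$.
\end{proof}

It remains to pass to the power $\cU^s$.

\begin{proof}[Proof of Theorem~\ref{thm:shift}]
Let $u_i$ be the vectors of Lemma~\ref{lem:main}. We claim that every coherent map $T$ from $\cU^s$ to $\ell_t$ satisfies
\begin{equation}\label{eq:power}
\sum_{i_1,\dots,i_s}\|T(u_{i_1}\otimes\dots\otimes u_{i_s})\|_t^t\le(1-\eta)^s\|T\|^t~.
\end{equation}
For $s=1$ this is Lemma~\ref{lem:main}. For $s>1$, define a coherent map $T'$ from $\cU$ to an $\ell_t$-sum of copies of $\ell_t$ by
\[
T'_\alpha g=\left(T_{(\alpha,\emptyset,\dots,\emptyset)}(g\otimes u_{i_2}\otimes\dots\otimes u_{i_s})\right)_{i_2,\dots,i_s}~.
\]
For fixed $\alpha$ and $g\in U_\alpha$, the maps $g'\mapsto T_{(\alpha,\alpha_2,\dots,\alpha_s)}(g\otimes g')$ form a coherent map on $\cU^{s-1}$, of norm at most $\|T\|\|g\|_p$. By induction, $\|T'\|^t\le(1-\eta)^{s-1}\|T\|^t$. Applying Lemma~\ref{lem:main} to $T'$ proves \eqref{eq:power}.

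Suppose that $A_s$ embeds into $L_t$ with distortion $D$. A finite subset of $L_t$ is isometric to a subset of some $\ell_t^m$ \cite{Bal90}, so we may take the target to be $\ell_t$. If $D\le M$, substitute the random map of Lemma~\ref{lem:linear} into \eqref{eq:power} and take expectations. By Jensen's inequality, $2^{-t}\le(1-\eta)^s(2D)^t$. Thus
\[
D\ge\tfrac14\,e^{\eta s/t}~,
\]
and this also holds if $D>M$.

Given $n$, take $s=\lfloor\log\log n/(Ck^2)\rfloor$, with $C$ large enough that \eqref{eq:size} gives $|A_s|\le n$. Add arbitrary points to reach $n$ points. The resulting set needs distortion at least
\[
\tfrac1{12}\,(\log n)^{\eta/(Ctk^2)}~.
\]
If $s=0$ this number is less than $1$, and any set will do. Since $k=O(\log(1/\epsilon))$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $c_0<1$ be a constant for which Theorem~\ref{thm:shift} holds, and put $K=2+\log_2(1/c_0)$. Define $\epsilon\in(0,1)$ by
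\[
\log^2(1/\epsilon)=\frac{c_0\log\log n}{K\log D}~.
\]
If $D\le(\log n)^c$ and $c$ is small enough, then $\epsilon\le c_0$. Theorem~\ref{thm:shift} then gives an $n$-point set $A$ that needs distortion at least $c_0D^K\ge D^2$ in $L_{p+\epsilon}$. The identity from $\ell_p^d$ to $\ell_{p+\epsilon}^d$ has distortion at most $d^\epsilon$. So if $A$ embeds into $\ell_p^d$ with distortion $D$, then $d^\epsilon\ge D$. This says that $\log d\ge\epsilon^{-1}\log D$, which is the required bound.
\end{proof}

\begin{remark}\label{rem:sub}
Theorem~\ref{thm:main} remains true with $\ell_p^d$ replaced by any $d$-dimensional subspace of $L_p$. Indeed, take an Auerbach basis $g_1,\dots,g_d$ of the subspace, and change density by $\frac1d\sum|g_i|^p$. We obtain an isometric copy on a probability space, on which $\|g\|_\infty\le d\|g\|_p$. On this copy, $\|g\|_p\le\|g\|_{p+\epsilon}\le d^{\epsilon}\|g\|_p$.
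\end{remark}

\section{Embeddings of $A_s$ are Linear on Average}\label{sec:linear}

In this section we prove Lemma~\ref{lem:linear}. We smooth the embedding once at each node on the way down $\cU^s$, at rapidly decreasing scales, and then differentiate. Each smoothing is too fine to disturb the derivatives taken above it.

Write $V_\alpha$ for the subspaces of $\cU^s$, $B_\alpha$ for their unit balls, and $o$ for the root. We need the following fact about smoothing. Let $\mu$ be the uniform probability measure on $\rho B_\alpha$. This ball and its translate by $u\in V_\alpha$ share a ball of radius $\rho-\|u\|$ when $\|u\|<\rho$, and $\dim V_\alpha\le M$. So for bounded measurable $g$ on $V_\alpha$,
\begin{equation}\label{eq:smooth}
g*\mu\ \text{ is }\ \frac{2M\|g\|_\infty}{\rho}\text{-Lipschitz on }V_\alpha~.
\end{equation}
If $g$ is $\Lambda$-Lipschitz, we may apply this to its partial derivatives, which exist almost everywhere. It follows that $g*\mu$ is continuously differentiable on $V_\alpha$, and that $\partial_u(g*\mu)$ is $(2M\Lambda/\rho)$-Lipschitz for every unit vector $u\in V_\alpha$.

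\begin{proof}[Proof of Lemma~\ref{lem:linear}]
Normalize the embedding $f$ so that $\|x-y\|\le\|f(x)-f(y)\|\le D\|x-y\|$ on $A_s$. By the theorem of Johnson, Lindenstrauss and Schechtman \cite{JLS86}, a Lipschitz map from an $n$-point subset of a metric space to a Banach space extends to the whole space, with its Lipschitz constant multiplied by $O(\log n)$. In view of \eqref{eq:size}, we may therefore assume that $f$ is defined on all of $L_p(\Omega^s)$ and is $\Lambda$-Lipschitz there, with $\Lambda=M^6$. Moving to nearby net points, we get
\begin{equation}\label{eq:coarse}
\|x-y\|-4\Lambda\delta\le\|f(x)-f(y)\|\le D\|x-y\|+4\Lambda\delta\qquad\text{for all }\alpha\text{ and all }x,y\in3B_\alpha~.
\end{equation}

For a node $\alpha$ of depth $j$, let $\rho_j=\kappa^{j+1}$, and let $\mu_\alpha$ be the uniform probability measure on $\rho_jB_\alpha$. Define $f_\alpha=f_{\alpha^-}*\mu_\alpha$, where $\alpha^-$ is the parent of $\alpha$, and $f_{o^-}$ means $f$. Each $f_\alpha$ is $\Lambda$-Lipschitz. It is an average of translates of $f$ by vectors of $2\kappa B_\alpha$.

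Choose $x$ uniformly at random from $B_o$, and let $S_\alpha:V_\alpha\to\ell_t$ be the derivative at $x$ of the restriction of $f_\alpha$ to $V_\alpha$. We check three properties of these linear maps.

First, they are bounded. Let $\alpha$ have depth $j$, let $u\in V_\alpha$ be a unit vector, and put $h=\kappa\rho_j$. Note that $\delta\le\kappa h$. By \eqref{eq:coarse} and the Lipschitz bound on $\partial_uf_\alpha$,
\begin{equation}\label{eq:upper}
\|S_\alpha u\|\le\frac{\|f_\alpha(x+hu)-f_\alpha(x)\|}h+\frac{2M\Lambda h}{\rho_j}\le D+6M\Lambda\kappa~.
\end{equation}

Second, they are almost coherent. Let $\alpha'$ be a child of $\alpha$, where $\alpha$ has depth $j$. Then $f_{\alpha'}-f_\alpha=g*\mu_\alpha$, where $g=f_{\alpha^-}*\mu_{\alpha'}-f_{\alpha^-}$ satisfies $\|g\|_\infty\le\Lambda\rho_{j+1}$. By \eqref{eq:smooth},
\begin{equation}\label{eq:almost}
\big\|S_{\alpha'}|_{V_\alpha}-S_\alpha\big\|\le2M\Lambda\kappa~.
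\end{equation}

Third, $S_o$ is large on average. Let $u\in V_o$ be a unit vector, and now put $h=\sqrt\kappa$. Since $\|f_o-f\|_\infty\le\Lambda\kappa$, the lower bound in \eqref{eq:coarse} gives
\[
h-6\Lambda\kappa\le\|f_o(x+hu)-f_o(x)\|\le\int_0^h\|\partial_uf_o(x+\theta u)\|\,d\theta~.
\]
Apply \eqref{eq:smooth} to the function $\|\partial_uf_o\|\le\Lambda$ and the ball $B_o$. It shows that the expectation of the integrand is at most $\E\|S_ou\|+2M\Lambda h$. Hence
\begin{equation}\label{eq:lower}
\E\|S_ou\|\ge1-8M\Lambda\sqrt\kappa\ge\frac12~.
\end{equation}

Finally, we make the maps exactly coherent. Put $T_o=S_o$. For a child $\alpha'$ of $\alpha$, use an Auerbach basis to choose a projection $P:V_{\alpha'}\to V_\alpha$ of norm at most $M$, and put
\[
T_{\alpha'}=S_{\alpha'}+(T_\alpha-S_{\alpha'})P~.
\]
Then $T_{\alpha'}$ extends $T_\alpha$. By \eqref{eq:almost}, $\|T_{\alpha'}-S_{\alpha'}\|\le M(\|T_\alpha-S_\alpha\|+2M\Lambda\kappa)$. The tree has height at most $M$, so $\|T_\alpha-S_\alpha\|\le4M^{M+1}\Lambda\kappa$ at every node. Since $\kappa=M^{-4M}$, this bound and \eqref{eq:upper} give $\|T\|\le D+1\le2D$. The lower bound at the root is \eqref{eq:lower}.
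\end{proof}

\end{document}
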